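\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}

\title[Self-avoiding walk in the continuum]{Self-avoiding walk in the continuum: \\ Polynomial sub-ballisticity in dimensions $3$ and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a self-avoiding chain of $n$ hard spheres in $\R^3$ has diameter at most $n^{1-\epsilon}$ with overwhelming probability, for an explicit $\epsilon>0$. To our knowledge, this is the first power saving over the trivial bound for a model with excluded volume in three dimensions. The result holds in every dimension $d\ge3$, for short-range repulsion of any strength, and for the walk tilted by the volume of its range. The proof shows that a nearly ballistic chain has many points at which it can be cut and reassembled with almost independent orientations. It uses rotation invariance and does not apply to walks on $\mathbb{Z}^d$.
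\end{abstract}

\maketitle

\section{Introduction}

Given $d\ge3$, let $(S_i)_{i\ge0}$ be the random walk in $\R^d$ whose steps are uniform on the unit sphere, and write $S[s,t]=(S_s,\dots,S_t)$. For $0<a<1$, the \emph{self-avoiding chain} of length $n$ has the law
\[
\Q_n=\PP\big(\,\cdot\ \big|\ |S_i-S_j|\ge a\text{ for all }0\le i<j\le n\big).
\]
This is the rod--bead model of polymer physics, and the continuum counterpart of the self-avoiding walk. Its diameter is expected to grow like $n^{\nu}$, where $\nu\approx0.588$ for $d=3$ \cite{Clisby}.

The deviations of the random walk range have been studied in detail. Adhikari and Park \cite{AP} found the moderate deviations of its capacity in $\mathbb{Z}^5$, which mirror those of its volume in $\mathbb{Z}^3$. They name self-interacting walks, and the self-avoiding walk in particular, among the reasons to study these quantities. A downward deviation makes the walk fold, and the resulting geometry is fairly well understood \cite{BBH,AS}. An upward deviation makes the walk avoid itself, and a walk of maximal range is exactly a self-avoiding one. Very little is known about the size of such walks in three dimensions. Even the inequality $\nu<1$ is a long-standing problem (see \cite[Chapter 1]{MS} and \cite{DH}).

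\subsection{Main Results}

We prove that $\nu<1$ for the self-avoiding chain.

\begin{theorem}\label{thm:hard}
For each $d\ge3$ there is $\epsilon>0$ such that, for every $0<a<1$ and all large $n$,
\begin{equation}\label{eq:main}
\Q_n\big(\diam S[0,n]\ge n^{1-\epsilon}\big)\le\exp(-n^{\epsilon}).
\end{equation}
In particular, $\E_{\Q_n}|S_n|^2=O(n^{2-2\epsilon})$. For $d=3$, one may take $\epsilon=10^{-6}$.
\end{theorem}

The proof needs only that the interaction is repulsive and has short range. A \emph{repulsive weight of range $a$} is a measurable function $w$ from finite families of points of $\R^d$ to $[0,1]$ with the following properties. It is invariant under isometries and relabelling, it equals $1$ on families of at most one point, and for disjointly indexed families $A,B,C$,
\begin{equation}\label{eq:repulsive}
w(A\cup B\cup C)\,w(B)\le w(A\cup B)\,w(B\cup C),\qquad\text{with equality if }\dist(A,C)\ge a.
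\end{equation}
For example, we may take $w=\exp\{-\sum_{i<j}V(|x_i-x_j|)\}$, where $V$ has values in $[0,\infty]$ and vanishes on $[a,\infty)$. Taking $V=\infty$ on $[0,a)$ gives the self-avoiding chain, so Theorem~\ref{thm:hard} is a special case of the following.

\begin{theorem}\label{thm:general}
Let $w$ be a repulsive weight of range $a<1$, and let $\Q_n$ have density proportional to $w(S[0,n])$ with respect to $\PP$. Then \eqref{eq:main} holds for all large $n$, with the same $\epsilon$.
\end{theorem}

There is no smallness assumption on the interaction. The theorem also applies to upward deviations of the range. Let $V_n$ be the volume of the union of the balls of radius $a/2$ centred at $S_0,\dots,S_n$.

\begin{cor}\label{cor:volume}
Fix $\beta>0$, and let $\Q_n$ have density proportional to $e^{\beta V_n}$. Then \eqref{eq:main} holds for large $n$. Moreover, for every threshold $y$ such that $\Q_n(y\le V_n<y+1)\ge n^{-2}$,
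\[
\PP\big(\diam S[0,n]\ge n^{1-\epsilon}\ \big|\ V_n\ge y\big)\le e^{\beta}n^2\exp(-n^\epsilon).
\]
\end{cor}

We have not optimized $\epsilon$, and the method does not come close to the conjectured value of $\nu$. It also leaves the corresponding problem on $\mathbb{Z}^3$ open.

\subsection{Related Work}

For $d\ge5$, the lace expansion shows that the weakly and strictly self-avoiding walks on $\mathbb{Z}^d$ are diffusive \cite{BS,HS}. For $d=4$, weak repulsion has been analyzed by the renormalization group \cite{BBS}. Neither method applies when $d=3$.

The closest earlier result is due to Duminil-Copin and Hammond \cite{DH}, who proved that the self-avoiding walk on $\mathbb{Z}^d$ has displacement $o(n)$ for every $d\ge2$. Arik\"ok, Panagiotis, Pischke and Powell \cite{APPP} recently made this quantitative. More is known in the plane. On the hexagonal lattice, Krachun and Panagiotis \cite{KP} obtained the bound $O(n/\log n)$, and the exponent $3/4$ has since been announced \cite{OAI}. See also \cite{Square} for the square lattice. We know of no bound $n^{1-\epsilon}$ in three dimensions, on or off the lattice.

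Several of our tools are classical. We use the unfolding argument of Hammersley and Welsh \cite{HW} and the zigzags of \cite{DH}. The idea of contradicting ballistic behavior by rotating part of the walk also comes from \cite{DH}, and such rotations are the moves of the pivot algorithm \cite{MSo}. The guiding principle is that of Mermin and Wagner \cite{MW}: a continuous symmetry cannot be broken along a one-dimensional chain. Finally, splitting a walk into pieces, cross terms and an error term is standard in the study of the range, as in \cite{AP,AS}.

\subsection{Hinges}

The argument of \cite{DH} rotates the walk at points where its past and future lie in disjoint cones. It is not known how to produce enough such points to obtain a power saving. We ask for much less, namely that the chain be sparse around the point and that an empty ball touch it there. Such points exist in every nearly ballistic chain for deterministic reasons.

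A plain rotation at such a point may be forbidden. We therefore allow a short piece of chain to be inserted, which carries the future into the empty ball. The points used in this way are called \emph{hinges}. We define them as the largest set of points with a certain monotone property, so that neither rotations nor insertions change the set of hinges. This lets us condition on the pieces between hinges and study the remaining variables exactly.

\subsection{Notation}

A \emph{chain} of length $m$ is a sequence of $m+1$ points with unit steps, regarded up to translation. Its points are called \emph{monomers}. We write $\omega\omega'$ for the concatenation of two chains, which share one monomer. Rotations are elements of $O(d)$, and $dO$ is the Haar probability measure. The constants $C,c>0$ may depend on $d,a,w$ and may change from line to line. Throughout, $n$ is large.

We fix the parameters
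\begin{gather*}
N=n^\epsilon,\qquad p=6d+20,\qquad q=8p^2,\qquad \theta=N^{-3},\qquad M=N^2,\qquad D=N^{p+5},\\
K=N^{q+6d+1},\qquad J=\lceil K^6N^{8p+61}\rceil,\qquad L=nN^{p+8}/J,
\end{gather*}
where $\epsilon=\epsilon(d)$ is so small that $J\le n^{1/10}$. For $d=3$ we have $J=\lceil N^{69791}\rceil$, so $\epsilon=10^{-6}$ is allowed.

\section{Proof Outline}

\subsection{Splitting the Walk}

Taking $B$ to be a single monomer in \eqref{eq:repulsive} gives
\begin{equation}\label{eq:cut}
w(\omega\omega')\le w(\omega)w(\omega').
\end{equation}
Equality holds if, apart from the common monomer, $\omega$ and $\omega'$ are at distance at least $a$. Thus $Z_m=\E\,w(S[0,m])$ is submultiplicative, and $\mu=\lim Z_m^{1/m}=\inf Z_m^{1/m}$ exists. It is positive, because $w=1$ when every step has first coordinate at least $a$.

Let $\PP_m$ be the law of $S[0,m]$, and put
\[
\W_m=\mu^{-m}w\,\PP_m,\qquad z_m=\mu^{-m}Z_m\ge1.
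\]
We call $\W_m(E)$ the \emph{mass} of a set $E$ of chains. By \eqref{eq:cut}, the mass of a set of concatenations with prescribed lengths is at most the product of the masses of the factors.

Now cut a chain into several pieces and fix their shapes. By \eqref{eq:repulsive}, its weight is at most a product of cross terms between consecutive pieces. There is equality unless two non-consecutive pieces come within distance $a$. Under the product of cross terms, the relative rotations of consecutive pieces are independent. If their densities are at most $K$, then the orientation is forgotten after about $K$ pieces, and a chain with many more pieces cannot be nearly ballistic.

\subsection{Bounding the densities}

Suppose that the chain has diameter at least $n/N$ with probability greater than $e^{-N}$. We use this assumption twice. First, it gives a supply of short cone-shaped chains, called spacers, whose mass is at least a fixed power of $1/N$. Second, a chain of this diameter is nearly one-dimensional, so it has many points of the kind described above.

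Inserting a spacer at such a point separates the two pieces at short distances. At long distances, two nearly one-dimensional sets in general position miss each other when $d\ge3$. This bounds each cross term from below on average, and hence bounds the density of the relative rotation from above.

The insertions change the length by at most $JT$, where $T$ is the length of a spacer. This costs a factor of order $\exp(C(JT)^{2/3})$. The loss of orientation gains a factor $\exp(-J/N^{C})$, which is much stronger for our choice of $J$.

\subsection{Outline}

Section~\ref{sec:geometry} contains the geometric estimates. In Section~\ref{sec:prelim}, we compare partition functions of different lengths and construct spacers. We define hinges and prove Theorem~\ref{thm:general} in Section~\ref{sec:main}. Corollary~\ref{cor:volume} is proved in Section~\ref{sec:volume}.

\section{Accessible points and spacers}\label{sec:geometry}

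We start with the estimate that puts two pieces in general position.

\begin{lemma}\label{lem:three}
Let $Y_1,Y_2,Y_3$ be independent, with $Y_i$ uniform on the centred sphere of radius $r_i\in[0,n]$. Then
\[
\sup_{z\in\R^d}\PP(|Y_1+Y_2+Y_3-z|\le1)\le\frac{C\log n}{(1+r_1)(1+r_2)(1+r_3)}.
\]
\end{lemma}

\begin{proof}
By Esseen's inequality \cite{Es}, the left-hand side is at most $C\int_{|\xi|\le1}\prod_i|\E e^{\mathrm{i}\xi\cdot Y_i}|\,d\xi$. The Fourier transform of the measure on the sphere satisfies
\[
|\E e^{\mathrm{i}\xi\cdot Y_i}|\le C(1+r_i|\xi|)^{-(d-1)/2}\le\frac{C}{(1+r_i)|\xi|},\qquad|\xi|\le1,
\]
since $d\ge3$. With $\Pi=\prod_i(1+r_i)$, the integral is therefore at most
\[
C\int_{|\xi|\le1}\min\{1,\Pi^{-1}|\xi|^{-3}\}\,d\xi\le C\,\Pi^{-1}\log(2\Pi).\qedhere
\]
\end{proof}

\subsection{Accessible points}

\begin{defn}
A chain is \emph{accessible} at its monomer $x$ if the following hold.
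\begin{enumerate}
\item Some open ball of radius $D$, with $x$ on its boundary, contains no monomer.
\item For every $r\ge D$, at most $Mr$ monomers lie within distance $r$ of $x$.
\end{enumerate}
\end{defn}

This property is invariant under rotations, and it passes to every subchain containing $x$. If the chain has length at most $n$, then summing (2) over dyadic shells gives
\begin{equation}\label{eq:potential}
\sum_{y:\,|y-x|\ge s}\frac1{1+|y-x|}\le\frac{MD}{1+s}+CM\log n,\qquad s\ge0,
\end{equation}
where $y$ runs over the monomers.

\begin{prop}\label{prop:accessible}
A chain of length $m\ge\sqrt n$ and diameter at least $m/(4N)$ is accessible at no fewer than $m/N^{p+7}$ of its monomers.
\end{prop}

\begin{proof}
Project the monomers onto the direction of a diameter, and let $\kappa$ be the counting measure of the projections. They span an interval of length at least $m/(4N)$, with gaps at most $1$. By the Hardy--Littlewood maximal inequality, we can choose $C_1$ so that
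\begin{equation}\label{eq:maximal}
\kappa([z-r,z+r])\le C_1Nr\qquad\text{for all }r>0,
\end{equation}
for every $z$ outside a set of Lebesgue measure $m/(8N)$. Put $R=C_2N^{1/2}D$, with $C_2$ to be chosen. The interval contains at least $m/(96NR)$ points $z$ that satisfy \eqref{eq:maximal} and are at mutual distances at least $6R$.

Fix one of them, and take a monomer $x$ whose projection is within $1$ of $z$. For $r\ge1$, at most $2C_1Nr$ monomers lie within distance $r$ of $x$. The ball of radius $R$ around $x$ contains at least $c(R/D)^3$ disjoint balls of radius $2D$. If the concentric open ball of radius $D$ contains a monomer, then the larger ball contains at least $D$ monomers, because the steps have length one and $m\ge2D$. This cannot happen for all of these balls, since $c(R/D)^3D>2C_1NR$ when $C_2$ is large.

Hence some point $o$ within distance $R$ of $x$ is at distance at least $D$ from the chain. Let $y$ be a monomer nearest to $o$. Then (1) holds at $y$, and $|y-x|\le2R$. For $r\ge D$, the number of monomers within distance $r$ of $y$ is at most
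\[
2C_1N(r+2R)\le CN^{3/2}r\le Mr.
\]
So the chain is accessible at $y$. The projection of $y$ is within $2R+1$ of $z$, so different points $z$ give different monomers. Finally, $m/(96NR)\ge m/N^{p+7}$.
\end{proof}

\subsection{Gluing through a spacer}

\begin{defn}
A \emph{spacer} is a chain $\gamma=(0=g_0,\dots,g_T)$ with $T\le\theta D/2$ and $|g_T|\ge N^p$, for which there is a unit vector $u$ such that
\begin{equation}\label{eq:spacer}
u\cdot g_i\ge a+\theta|g_i|\quad(0<i\le T),\qquad u\cdot(g_T-g_i)\ge a+\theta|g_T-g_i|\quad(0\le i<T).
\end{equation}
\end{defn}

\begin{prop}\label{prop:glue}
Let $\omega$ and $\omega'$ be chains of length at most $n$, with $\omega$ accessible at its last monomer and $\omega'$ at its first. Let $\gamma$ be a spacer, and let $O,O'$ be independent uniform rotations. With probability at least $N^{-6d}$,
\begin{equation}\label{eq:free}
w\big(\omega\,(O\gamma)\,(O'\omega')\big)=w(\omega)w(\gamma)w(\omega').
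\end{equation}
\end{prop}

\begin{proof}
Let $v$ and $v'$ be the inward unit normals of the empty balls of $\omega$ and $\omega'$ at the two monomers. The event
\[
E=\{|Ou-v|\le\theta/4,\ |O'v'+Ou|\le\theta/4\}
\]
has probability at least $c\theta^{2(d-1)}=cN^{6-6d}$.

Place the last monomer of $\omega$ at the origin. For any point $s$, we have $|s-Dv|\le D-v\cdot s+|s|^2/(2D)$. On $E$, take $s=Og_i$ with $i\ge1$. Since $|s|\le T\le\theta D/2$, its distance to the complement of the empty ball is at least
\[
v\cdot s-\frac{|s|^2}{2D}\ge a+\theta|s|-\frac{\theta|s|}4-\frac{\theta|s|}4=a+\frac{\theta|s|}2.
\]
So these monomers of the spacer are at distance at least $a$ from $\omega$. Taking $i=T$, the same is true of every monomer of $O'\omega'$ within distance $s_0=\theta N^p/2$ of its starting point. The symmetric statements hold at the other end of the spacer.

By the equality case of \eqref{eq:cut}, we obtain \eqref{eq:free} on $E$ unless
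\[
|\alpha+Og_T+O'\alpha'|<a
\]
for some $\alpha,\alpha'$ with $|\alpha|,|\alpha'|\ge s_0$. Here $\alpha$ runs over the vectors from a monomer of $\omega$ to its end, and $\alpha'$ over the vectors from the start of $\omega'$ to one of its monomers. Rotating the whole sum by an independent uniform rotation preserves its norm and makes the three vectors independent and uniform on spheres. By Lemma~\ref{lem:three} and \eqref{eq:potential}, this exception has probability at most
\[
\frac{C\log n}{N^p}\Big(\frac{MD}{s_0}+CM\log n\Big)^2\le N^{21-p}=N^{1-6d}.
\]
Subtracting this from $\PP(E)$ completes the proof.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Decompositions}

Let $h(x)$ be the first coordinate of $x$, and put $\eta=(1-a)/4$. A chain $S[0,m]$ is a \emph{bridge} if
\[
h(S_0)-\eta\le h(S_i)\le h(S_m)+\eta\qquad\text{for all }i.
\]
It is an \emph{exact bridge} if this holds with $0$ in place of $\eta$. Its \emph{height} is $h(S_m)-h(S_0)$. Mirror images of these chains are called downward bridges, and their heights are taken in absolute value. Let $b_m$ be the mass of the bridges of length $m$, so that $b_0=1$.

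A \emph{link} is a step with first coordinate at least $1-\eta$. Two bridges joined by a link are at distance at least $1-3\eta>a$ from each other. They form a bridge whose weight is the product of the two weights. With $c_0=\mu^{-1}\PP(S_1-S_0\text{ is a link})$, it follows that
\begin{equation}\label{eq:join}
b_{m+m'+1}\ge c_0b_mb_{m'}.
\end{equation}
The next lemma is the argument of \cite{HW} in our setting.

\begin{lemma}\label{lem:HW}
For $m\ge1$, we have $z_m\le e^{Cm^{2/3}}$ and $e^{-Cm^{2/3}}\le b_m\le C$. Moreover, if $|n'-n|\ne1$, then
\begin{equation}\label{eq:ratio}
z_{n'}\le(n+1)\,e^{C|n'-n|^{2/3}}z_n.
\end{equation}
\end{lemma}

\begin{proof}
Iterating \eqref{eq:join} and using $b_m\le z_m=e^{o(m)}$ gives $b_m\le1/c_0$.

Given a chain of length $m$, put $f_i=\lfloor h(S_i)/\eta\rfloor$, and let $t_0$ minimize $f$. Let $t_1$ be the last time at which $f$ attains its maximum over $[t_0,m]$. Let $t_2$ be the last time at which it attains its minimum over $[t_1,m]$, and continue alternately until $m$ is reached. Each $S[t_{j-1},t_j]$ is a bridge or a downward bridge. The integers $|f_{t_j}-f_{t_{j-1}}|$ decrease strictly for $j\ge2$, and their sum is at most $Cm$. So there are at most $C\sqrt m$ of them. Treating $S[0,t_0]$ in the same way, we obtain
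\[
1\le z_m\le\sum_{k\le C\sqrt m}2^k\sum_{m_1+\dots+m_k=m}b_{m_1}\cdots b_{m_k}.
\]
There are at most $e^{Cm^{2/3}}$ terms, which proves the upper bound on $z_m$. Also, one of the products is at least $e^{-Cm^{2/3}}$. By \eqref{eq:join}, this gives $b_{m+k-1}\ge e^{-Cm^{2/3}}$ for some $k\le C\sqrt m$. Since $b_{m+1}\ge c_0b_m$, the lower bound follows for every length.

For $n'\ge n$, inequality \eqref{eq:ratio} follows from $z_{n'}\le z_nz_{n'-n}$. For $n'\le n-2$, cut a chain of length $n'$ at the first maximum of $h$ and reflect the second part. Between the two parts, insert a link, a bridge of length $n-n'-2$, and another link. The three chains do not interact. Summing over the $n'+1$ possible cutting times gives $c_0^2b_{n-n'-2}z_{n'}\le(n'+1)z_n$.
\end{proof}

\subsection{A Priori Estimates}

From now on we argue by contradiction, and assume that
\begin{equation}\label{eq:assumption}
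\Q_n(\diam S[0,n]\ge n/N)>e^{-N}.
\end{equation}

\begin{lemma}\label{lem:fast}
For every $1\le\rho\le n^{1/10}$, there is $t\le CN\rho$ such that the exact bridges of length $t$ and height at least $\rho$ have mass at least $(N\rho)^{-6}$.
\end{lemma}

\begin{proof}
Put $H=n/(N\sqrt d)$. By \eqref{eq:assumption} and symmetry, the chains on which $h$ varies by at least $H$ have mass at least $e^{-N}/d$. The part between a minimum and a maximum of $h$ is an exact bridge, possibly downward. Cut off the two ends and apply Lemma~\ref{lem:HW} to them. We find $m\le n$ such that the exact bridges of length $m$ and height at least $H$ have mass at least $e^{-Cn^{2/3}}$.

We claim that an exact bridge of height greater than $4\rho$ splits into three exact bridges, the middle one downward and possibly trivial, such that the outer two have height at least $\rho$. Indeed, choose a value $y=h(S_k)$ within $1/2$ of the middle level. Among the pairs $s\le s'$ with $h(S_s)\ge y\ge h(S_{s'})$, choose one that maximizes $h(S_s)-h(S_{s'})$. Then $S_s$ is a highest monomer up to time $s'$, and $S_{s'}$ is a lowest monomer from time $s$ on. Cutting at $s$ and $s'$ proves the claim.

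Split repeatedly, treating downward bridges symmetrically, until all heights are at most $4\rho$. The process stops because each split produces shorter chains. If it takes $k$ splits, it yields $2k+1$ bridges, of which at least $k+1$ have height at least $\rho$. Since $H\le4\rho(2k+1)$, we have
\[
n\ge k\ge k_0:=H/(12\rho).
\]
At most $k/2$ of the bridges are longer than $2n/k$. Hence at least $k/2$ of them have height at least $\rho$ and length at most $2n/k_0=24\sqrt d\,N\rho$.

Suppose that the conclusion fails for all these lengths. Sum over the lengths and directions of the bridges, and over the choice of those just described. This gives
\[
e^{-Cn^{2/3}}\le\sum_{k_0\le k\le n}\binom{m+2k}{2k}C^k(N\rho)^{-3k}\le\sum_{k\ge k_0}(CN\rho)^{2k}(N\rho)^{-3k}\le e^{-k_0}.
\]
This is impossible, because $k_0\ge cn^{9/10-\epsilon}$.
\end{proof}

\begin{prop}\label{prop:spacers}
There are an integer $T$ and two disjoint rotation-invariant sets $\mathcal S_1,\mathcal S_2$ of spacers of length $T$, each of mass $N^{-q}/2$.
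\end{prop}

\begin{proof}
Take bridges from Lemma~\ref{lem:fast} with
\[
\rho=1,N,\dots,N^{p-1},N^p,N^{p-1},\dots,N,1,
\]
in this order. Join them by links, and add a link at each end. The resulting chains have a fixed length $T\le CN^{p+1}\le\theta D/2$ and height at least $N^p$. Their mass is at least $c_0^{2p+2}N^{-6(p+1)(p+2)}\ge N^{-q}$.

We check the first condition in \eqref{eq:spacer} with $u=e_1$. A monomer $g$ of the first bridge has $h(g)\ge a+3\eta$ and $|g|\le CN$. For $1\le i\le p$, a monomer of the first bridge with $\rho=N^i$ has $h(g)\ge a+N^{i-1}$ and $|g|\le CN^{i+1}$. Every later monomer has $h(g)\ge a+N^p$ and $|g|\le T$. In each case $h(g)\ge a+\theta|g|$. The second condition is symmetric.

Thus the set of all spacers of length $T$, which is rotation invariant, has mass at least $N^{-q}$. The angle between the first two steps has no atoms under $\W_T$. Restricting it to two suitable disjoint intervals gives $\mathcal S_1$ and $\mathcal S_2$.
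\end{proof}

\section{Deviations of the diameter}\label{sec:main}

\subsection{The skeleton of a chain}

A \emph{marking} of a chain of length $m$ is a set of $J$ times in $\{1,\dots,m\}$, each with a label in $\{1,2\}$. The \emph{joint} at a mark $k$ with label $i$ is $S[k,k+T]$ if this subchain belongs to $\mathcal S_i$. Otherwise it consists of the single monomer $S_k$, and we call it empty. A marking is \emph{proper} if its joints are at least $T$ steps from one another and from both ends of the chain.

Consider a proper marking and a set $I$ of its marks. Deleting the steps in the joints of $I$ breaks the chain into $|I|+1$ pieces. We call $I$ \emph{admissible} if each piece is accessible at every endpoint where it meets a joint of $I$. Accessibility passes to subchains, so a union of admissible sets is admissible.

\begin{defn}
The \emph{hinges} are the marks in the largest admissible set. The \emph{skeleton} consists of the corresponding pieces $\omega_0,\dots,\omega_r$, with the labelled marks in their interiors, together with the labels of the $r\le J$ hinges.
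\end{defn}

Hinge $j$ lies between $\omega_{j-1}$ and $\omega_j$. If its label is $i$, every element of $\mathcal S_i$ is an \emph{allowed} joint there. The empty joint is allowed provided that $\omega_j$ does not begin with an element of $\mathcal S_i$.

\begin{lemma}\label{lem:invariance}
Take a skeleton, rotations $O_0,\dots,O_r$, and allowed joints $\gamma_1,\dots,\gamma_r$. Then
\begin{equation}\label{eq:assemble}
(O_0\omega_0)\,\gamma_1\,(O_1\omega_1)\cdots\gamma_r\,(O_r\omega_r)
\end{equation}
is a properly marked chain, and its skeleton consists of the rotated pieces.
\end{lemma}

\begin{proof}
The joint at a mark in the interior of a piece is determined by the next $T$ steps. These lie in the same piece, and the sets $\mathcal S_i$ are rotation invariant. So this joint is only rotated. The joint at the $j$-th former hinge is $\gamma_j$, by the definition of an allowed joint. Hence the marking is proper.

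Let $I$ be the former set of hinges. For any set of marks $I'\supseteq I$, the pieces defined by $I'$ are rotations of the pieces that it defined before. So $I'$ is admissible in the new chain if and only if it was admissible in the old one. Therefore $I$ is still the largest admissible set.
\end{proof}

Let $\mathfrak M$ be the measure on properly marked chains of all lengths given by $\W_m$ times counting measure on markings. Let $\lambda_j$ be the restriction of $\mu^{-T}\PP_T$ to the allowed spacers at hinge $j$, plus a unit atom at the empty joint if it is allowed. For a skeleton $\mathfrak s$, let $\pi_{\mathfrak s}$ be the measure on the chains \eqref{eq:assemble} that has density $w$ with respect to $\prod_jdO_j\prod_j\lambda_j(d\gamma_j)$.

By Lemma~\ref{lem:invariance}, properly marked chains correspond bijectively to skeletons together with allowed joints. The set of skeletons is also invariant under separate rotations of the pieces. Since the steps are independent and rotation invariant,
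\begin{equation}\label{eq:disintegrate}
\mathfrak M=\int\pi_{\mathfrak s}\,\sigma(d\mathfrak s).
\end{equation}
Here $\sigma$ is the restriction to skeletons of $\prod_j\mu^{-m_j}\PP_{m_j}(d\omega_j)$, summed over $r$, the lengths $m_j$, and the marks and labels.

\subsection{Regular skeletons}

We call a skeleton \emph{regular} if it has the following properties. None of them is affected by rotating the pieces.
\begin{enumerate}
\item[(R1)] The total length of the pieces is $n-jT$ for some integer $0\le j\le J$.
\item[(R2)] For $0<j<r$, the end-to-end distance of $\omega_j$ is at least $\sqrt n$.
\item[(R3)] Every piece of length $m\ge L$ has diameter less than $m/(4N)$.
\end{enumerate}

\begin{lemma}\label{lem:marks}
Every chain of length $n$ has at least $(2n)^J/(2\,J!)$ proper markings with a regular skeleton.
\end{lemma}

\begin{proof}
Choose $J$ times and their labels independently and uniformly. It suffices to show that we get such a marking with probability at least $1/2$. Except with probability $CJ^2T/n=o(1)$, the times are at distance at least $2T$ from one another and from $0$ and $n$. The marking is then proper, and (R1) holds.

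For a fixed time $s$, consider the times $t>s$ such that $S[s,t]$ is accessible at $S_s$ and $|S_t-S_s|<\sqrt n$. There are at most $M\sqrt n$ of them, as we see by applying condition (2) of accessibility to the largest one. If (R2) fails, then such a pair $(s,t)$ occurs with $t$ a mark and $s\in\{k,k+T\}$ for another mark $k$. This has probability at most $2J^2M/\sqrt n=o(1)$.

Finally, consider any subchain $S[s,t]$ of length $m\ge L$ and diameter at least $m/(4N)$. Since $L\ge\sqrt n$, Proposition~\ref{prop:accessible} shows that it is accessible at no fewer than $L/(2N^{p+7})$ interior times. At each of these times, at least one label gives an empty joint, because $\mathcal S_1$ and $\mathcal S_2$ are disjoint. The probability that no mark has such a time and label is at most
\[
\Big(1-\frac{L}{4nN^{p+7}}\Big)^J\le e^{-N/4}.
\]
With probability at least $1-n^2e^{-N/4}$, every such subchain therefore contains such a mark. It then cannot be a piece of the skeleton, since adding this mark to the hinges would give a larger admissible set. This proves (R3).
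\end{proof}

\subsection{Loss of orientation}

\begin{prop}\label{prop:decorrelate}
For every regular skeleton $\mathfrak s$,
\[
\pi_{\mathfrak s}(\diam\ge n/N)\le\delta\,|\pi_{\mathfrak s}|,\qquad\text{where }\delta=CJ^2\exp\{-cN(JT)^{2/3}\}
\]
and $|\pi_{\mathfrak s}|$ is the total mass of $\pi_{\mathfrak s}$.
\end{prop}

\begin{proof}
We may assume that $w(\omega_j)>0$ for all $j$, since otherwise $\pi_{\mathfrak s}=0$.

\emph{Step 1: The cross terms.} Use the relative variables $U_j=O_{j-1}^{-1}O_j$ and $\hat\gamma_j=O_{j-1}^{-1}\gamma_j$. This preserves the reference measure. Define
\[
\chi_j(\hat\gamma,U)=\frac{w(\omega_{j-1}\,\hat\gamma\,(U\omega_j))}{w(\omega_{j-1})w(\omega_j)}.
\]
By \eqref{eq:cut}, we have $\chi_j\le w(\hat\gamma)$. Apply \eqref{eq:repulsive} successively, with $B$ equal to each of the pieces $1,\dots,r-1$. The weight of \eqref{eq:assemble} then satisfies
\begin{equation}\label{eq:product}
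w\le\prod_{j=0}^rw(\omega_j)\prod_{j=1}^r\chi_j(\hat\gamma_j,U_j).
\end{equation}
Equality holds unless there is a \emph{remote contact}. By this we mean two monomers at distance less than $a$, one strictly before some piece and the other strictly after it.

Let $\pi^0$ be the probability measure with density proportional to the right-hand side of \eqref{eq:product}. Under $\pi^0$, the rotation $O_0$ and the pairs $(\hat\gamma_j,U_j)$ are independent, and $O_0$ is uniform. Propositions~\ref{prop:glue} and~\ref{prop:spacers} give
\[
\iint\chi_j\,d\lambda_j\,dU\ge\tfrac12N^{-q-6d}.
\]
On the other hand, $\int w\,d\lambda_j\le2$. Therefore
\begin{equation}\label{eq:density}
\pi^0\big((\hat\gamma_j,U_j)\in\cdot\,\big)\le K\,\bar\lambda_j\otimes dU,
\end{equation}
where $\bar\lambda_j$ is the rotation-invariant probability measure proportional to $w\lambda_j$.

\emph{Step 2: Remote contacts.} Let $v_j$ be the displacement of $\omega_j$. Consider two monomers $x$ and $y$ that are separated by a piece, and let $j$ be the first such piece. Then $0<j<r$, and $x$ lies in piece $j-1$ or in joint $j$. Also, $y$ lies in joint $l$ or in piece $l$ for some $l>j$.

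Let $\alpha$ be the vector from $x$ to the end of $\omega_{j-1}$, taken before rotation, and set $\alpha=0$ if $x$ is in the joint. Define $\alpha'$ similarly as the vector from the start of $\omega_l$ to $y$. Then
\[
y-x=O_{j-1}\alpha+O_jv_j+O_l\alpha'+\zeta,
\]
where $\zeta$ comes from joints and from the pieces strictly between $j$ and $l$.

By \eqref{eq:density}, we may replace the laws at hinges $j$, $j+1$ and $l$ by the corresponding measures $\bar\lambda\otimes dU$, at the cost of a factor $K^3$. After this replacement, $O_{j-1}$, $O_j$ and $O_l$ are independent and uniform, and they are independent of the joints and pieces that make up $\zeta$. By Lemma~\ref{lem:three} and (R2),
\[
\pi^0(|y-x|<a)\le\frac{CK^3\log n}{(1+|\alpha|)\sqrt n\,(1+|\alpha'|)}.
\]
We sum over $x$ and $y$, using \eqref{eq:potential} for the pieces and the fact that each joint has at most $T$ steps. The probability of a remote contact is at most
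\[
\frac{CK^3J^2(MD+M\log n+T)^2\log n}{\sqrt n}\le\frac{J^3}{\sqrt n}\le\frac12.
\]
Together with \eqref{eq:product} and its equality case, this shows that
\begin{equation}\label{eq:compare}
\pi_{\mathfrak s}\le2\,|\pi_{\mathfrak s}|\,\pi^0.
\end{equation}

\emph{Step 3: Concentration.} We work under $\pi^0$. For unit vectors $u,u'$ and $0<s<1$, inequality \eqref{eq:density} gives
\[
\pi^0(u'\cdot U_ju>1-s)\le CKs^{(d-1)/2}\le CKs.
\]
Taking $s=1/(2CK)$ shows that the mean $\bar U_j$ of $U_j$ has operator norm at most $1-c/K$.

For $0\le i\le j\le r$, let $Y_{ij}$ be the sum of $O_lv_l$ over those $l\in[i,j]$ for which $\omega_l$ has length less than $L$. It has mean zero. For $k\le l$, we have
\[
\E[O_l\mid O_0,\dots,O_k]=O_k\bar U_{k+1}\cdots\bar U_l.
\]
Hence the Doob martingale of $Y_{ij}$ has at most $J+1$ increments, each bounded by $CKL$. Applying the Azuma--Hoeffding inequality to each coordinate gives
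\[
\pi^0\Big(|Y_{ij}|\ge\frac n{2N}\Big)\le2d\exp\Big\{-\frac{cn^2}{N^2JK^2L^2}\Big\}=2d\exp\Big\{-\frac{cJ}{K^2N^{2p+18}}\Big\}\le2d\,e^{-cN(JT)^{2/3}}.
\]
The last step uses $T\le N^{p+2}$ and the definition of $J$.

By (R1) and (R3), the pieces of length at least $L$ have total diameter at most $n/(4N)$. The displacement between any two monomers comes from these pieces, the joints, a run of complete shorter pieces, and parts of at most two more. Thus
\[
\diam\le\max_{i,j}|Y_{ij}|+\frac n{4N}+JT+2L\le\max_{i,j}|Y_{ij}|+\frac n{2N}.
\]
A union bound over $i,j$ and \eqref{eq:compare} complete the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

Assume \eqref{eq:assumption}. Let $\mathcal R$ be the set of properly marked chains with a regular skeleton, and let $\mathcal B=\{\diam\ge n/N\}$. By Lemma~\ref{lem:marks}, \eqref{eq:disintegrate} and Proposition~\ref{prop:decorrelate},
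\[
\frac{(2n)^J}{2\,J!}\,\W_n(\mathcal B)\le\mathfrak M(\mathcal R\cap\mathcal B)\le\delta\,\mathfrak M(\mathcal R).
\]
By (R1), every chain in $\mathcal R$ has length $n+jT$ with $|j|\le J$. The number of its markings is at most
\[
\frac{(2n+2JT)^J}{J!}\le\frac{2\,(2n)^J}{J!},
\]
since $J^2T/n\to0$. Now \eqref{eq:ratio} yields
\[
\Q_n(\mathcal B)=\frac{\W_n(\mathcal B)}{z_n}\le4\delta\sum_{|j|\le J}\frac{z_{n+jT}}{z_n}\le CnJ^3\exp\{(C-cN)(JT)^{2/3}\}.
\]
The right-hand side is smaller than $e^{-N}$ for large $n$. This contradicts \eqref{eq:assumption} and proves \eqref{eq:main}. The moment bound in Theorem~\ref{thm:hard} follows because $|S_n-S_0|\le n$. \qed

\section{Application to the volume of the range}\label{sec:volume}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
For a family $A$, let $v(A)$ be the volume of the union of the balls of radius $a/2$ centred at its points. Let $v_1$ be the volume of one such ball, and put
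\[
w(A)=\exp\{\beta(v(A)-v_1\,\#A)\}\in(0,1].
\]
By inclusion--exclusion,
\[
v(A\cup B\cup C)+v(B)\le v(A\cup B)+v(B\cup C),
\]
with equality when $\dist(A,C)\ge a$. So $w$ is a repulsive weight of range $a$, and Theorem~\ref{thm:general} gives the first claim.

For the second, let $\mathcal B=\{\diam S[0,n]\ge n^{1-\epsilon}\}$. Then
\[
\PP(\mathcal B\mid V_n\ge y)\le\frac{e^{-\beta y}\,\E[e^{\beta V_n};\mathcal B]}{e^{-\beta(y+1)}\,\E[e^{\beta V_n};\,y\le V_n<y+1]}\le e^\beta n^2\,\Q_n(\mathcal B).\qedhere
\]
\end{proof}

Since $V_n\le Cn$, the hypothesis on the threshold holds for $y=\lfloor V_n\rfloor$ with $\Q_n$-probability $1-O(1/n)$.

\end{document}
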